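# The Γ-integral structure and Gamma conjecture II for all projective toric stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iritani identified the Γ̂-integral structure of a weak Fano toric orbifold with the lattice of Lefschetz thimbles of its mirror. We remove the positivity hypothesis. For every projective toric Deligne–Mumford stack, the Γ̂-integral structure is the lattice of thimbles whose critical values tend to zero at the large radius limit. We also show that the asymptotically exponential flat sections come from a full exceptional collection. This proves Gamma conjecture II, and hence Dubrovin's conjecture, for all smooth projective toric varieties and stacks.

## 1. Introduction

Write $\mathbf i=\sqrt{-1}$. Let $X$ be a smooth toric Deligne–Mumford stack of dimension $n\ge1$ with projective coarse space. Generic stabilizers are allowed.

### 1.1 Flat sections

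Let $H$ be the orbifold cohomology of $X$ and $K(X)$ the Grothendieck group of $D^b(X)$. Put $N=\dim H=\operatorname{rank}K(X)$. The big quantum product $\star_\tau$ converges near the large radius limit [CCIT2].

In the conventions of [I1, §3], the *Γ̂-integral structure* consists of the flat sections
$$s_E=L(\tau,z)z^{-\mu}z^{c_1}\Psi(E),\qquad \Psi(E)=(2\pi)^{-n/2}\,\widehat\Gamma_X\cup(2\pi\mathbf i)^{\deg/2}\operatorname{inv}^*\widetilde{\operatorname{ch}}(E),$$
for $E\in K(X)$. Flat sections satisfy
$$z\partial_zs=(z^{-1}\mathcal E\star_\tau-\mu)s,\tag{1}$$
where $\mathcal E$ is the Euler field. The inverse of $L(\tau,z)$ is the adjoint of $L(\tau,-z)$, and
$$[s_E,s_F):=\big(s_E(e^{-\pi\mathbf i}z),s_F(z)\big)=\chi(E,F).\tag{2}$$

Suppose $\star_\tau$ is semisimple, with normalized idempotents $\psi_j$ and $\mathcal E\star\psi_j=u_j\psi_j$. A phase $\phi$ is *admissible* if $e^{\mathbf i\phi}$ is parallel to no nonzero $u_i-u_j$. There is then a unique basis of flat sections $s_j^\phi$ such that $e^{u_j/z}s_j^\phi\to\psi_j$ as $z\to0$ in a sector $|\arg z-\phi|<\pi/2+\epsilon$ [GGI, §2.5]. *Gamma conjecture II* [GGI, Conjecture 4.6.1] asserts that this basis has the form $(s_{E_j})$ for a full exceptional collection $(E_j)$. It was stated for Fano manifolds, but makes sense as it stands for $X$.

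### 1.2 The mirror

A *presentation* consists of a lattice $\mathbb L$ of rank $r$ and vectors $D_1,\dots,D_m\in\mathbb L^\vee$ that span $\mathbb L^\vee_{\mathbb R}$ and lie in an open half-space. Put $D\zeta=\sum\zeta_iD_i$ and $\rho=\sum D_i$. A *wall* is a hyperplane spanned by some of the $D_i$. For $\omega$ on no wall, set
$$X_\omega=\big[\{Z\in\mathbb C^m:\omega\in\operatorname{cone}(D_i:Z_i\ne0)\}\,/\,\mathbb L\otimes\mathbb C^*\big].$$
Each $\xi\in\mathbb L^\vee$ gives a line bundle $\mathcal O(\xi)$, with first Chern class $\bar\xi$.

We write $X=X_\omega$ using the *full presentation*. Its coordinates correspond to the rays and to all nonzero Box elements of the stacky fan [I1, §4.1]. For a manifold this is the Cox presentation.

Call a pair $(\omega,\ell_0)$, with $\ell_0\in\mathbb L^\vee_{\mathbb C}$, *generic* if
$$\langle\omega,d\rangle\neq0\quad\text{and}\quad\langle\operatorname{Im}\ell_0,d\rangle\notin\pi\mathbb Q\qquad\text{for all }d\in\mathbb L\setminus0 .$$
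We approach the large radius limit along $\ell_t=-t\omega+\ell_0$, $t\to\infty$. The mirror is
$$Y_t=\{w=e^\zeta\in(\mathbb C^*)^m: D\zeta\in\ell_t+2\pi\mathbf i\,\mathbb L^\vee\},\qquad W=\sum w_i,\qquad\Omega=d^m\zeta/d^r\ell .$$

Call $J\subset\{1,\dots,m\}$ a *vertex set* if $(D_j)_{j\in J}$ is a basis of $\mathbb L^\vee_{\mathbb R}$ whose cone contains $\omega$. The interiors of these cones intersect in the extended Kähler cone $\mathcal C$. For $d\in\mathbb L_{\mathbb C}$ put $d_i=\langle D_i,d\rangle$ and $q^d=e^{\langle\ell,d\rangle}$. Let $\mathbb K$ be the set of $d$ such that, for some vertex set $J$, we have $d_j\in\mathbb Z_{\ge0}$ for all $j\in J$.

Power series in $q$ are indexed by $\mathcal C^\vee\cap\frac1{m_0}\mathbb L\supset\mathbb K$, with $m_0$ sufficiently divisible. We grade them by $|d|=\langle\omega,d\rangle$. The $I$-function is $I=\sum_{d\in\mathbb K}I_d$, where
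$$I_d=e^{\bar\ell/z}q^d\prod_{i=1}^m\frac{\prod_{c\le0}(\bar D_i+cz)}{\prod_{c\le d_i}(\bar D_i+cz)}\,\mathbf 1_d\qquad(c\in d_i+\mathbb Z).$$
Here $\mathbf 1_d$ is the unit of the inertia component $X_d=\{Z_i=0\text{ for }d_i\notin\mathbb Z\}$ with stabilizer $e^{-2\pi\mathbf id}$.

We use the following result, which needs no positivity.

**Mirror theorem** ([CCIT1]; [CCIT2, Theorems 1.1 and 1.3]). *There are a convergent series $\tau=\bar\ell+\sum_{d\neq0}\tau_dq^d$ and a formal series $v=1+\sum_{d\ne0}v_d(z)q^d$, with $v_d\in H[z]$, such that $I=L(\tau,z)^{-1}v$. The product $\star_\tau$ is a convergent series in $q$ whose constant term is the Chen–Ruan product.*

Let $\partial_i$ be the derivative in $\ell$ along $D_i$. For $b\in\mathbb Z^m_{\ge0}$ put
$$\Box_b=\prod_i\prod_{k=0}^{b_i-1}z(\partial_i-k).$$
Then $\Box_bI=L^{-1}v^b$, where $v^0=v$ and
$$v^{b+e_i}=z(\partial_i-b_i)v^b+(\partial_i\tau)\star v^b.\tag{3}$$
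The series $v^b$ is the image of $w^b\Omega$ under the formal mirror isomorphism. It diverges in general. For a constant $\kappa>0$, fixed in §5, we write $[\,\cdot\,]$ for the truncation of a series to the degrees $|d|\le\kappa/|z|$.

### 1.3 Previous results

Iritani [I1, Theorem 1.2], [I2] identified the Γ̂-integral structure with the thimble lattice when $\rho\in\overline{\mathcal C}$. This condition implies that $X$ is weak Fano. The mirror theorem he assumed was proved in [CCIT1]. Another proof in the Fano case is given in [AFW].

The case of general toric stacks is described as "a missing piece" in [CCIT2, Remark 1.4(4)]. The same gap causes the weak Fano hypothesis in [I4, Theorem 1.3].

Fang and Zhou [FZ] proved Gamma conjecture II for toric *Fano manifolds*, following a $K$-theoretic result of Galkin and Iritani [GI]. Hu, Ke, Li and Su [HKLS] proved it for blow-ups of $\mathbb P^2$ in at most eight points. These include some non-Fano toric surfaces.

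### 1.4 New results

Define the *lattice of small thimbles* by
$$\Lambda_t=H_n\big(\{\operatorname{Re}W>-1\},\{\operatorname{Re}W>1\};\mathbb Z\big),$$
where both sets are taken in $Y_t$. Let $q_t$ and $\tau_t$ be the values of $q$ and $\tau$ at $\ell_t$.

**Theorem A.** *Let $X$ be any projective toric Deligne–Mumford stack as above, and let $(\omega,\ell_0)$ be generic. The following hold for large $t$.*

1. *Exactly $N$ critical points of $W$ satisfy $|\operatorname{Re}W|\le1$. They are nondegenerate. Their values tend to $0$, have distinct real parts, and are the eigenvalues of $\mathcal E\star_{\tau_t}$.*
2. *The explicit cycles of §2 define an isomorphism $\Gamma:K(X)\to\Lambda_t$.*
3. *For $b$ in any fixed finite set and all $E\in K(X)$, as $z\to+0$,*
$$\int_{\Gamma(E)}w^be^{-W/z}\,\Omega=(2\pi z)^{n/2}\big([v^b](q_t,-z),\,s_E(\tau_t,z)\big)+O(e^{-c/z}),\tag{4}$$
*with $c>0$ independent of $t$. Each $[v^b](q_t,z)$ has a limit as $z\to0$. For a suitable finite set of $b$, these limits form a basis of $H$.*

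By part 1, the error in (4) is exponentially smaller than every nonzero flat section. So (4) determines the flat section attached to a cycle, and $\Lambda_t$ corresponds exactly to the Γ̂-integral structure.

**Theorem B.** *Gamma conjecture II holds for every such $X$. That is, for each semisimple point of the connected domain of convergence and each admissible phase $\phi$, there is a full exceptional collection $(E_1,\dots,E_N)$ in $D^b(X)$ with $s_{E_j}=s_j^\phi$, for a suitable numbering.*

In particular the Stokes matrix is $(\chi(E_i,E_j))$, as Dubrovin conjectured, and the Γ̂-integral structure is compatible with the Stokes structure.

### 1.5 Method

We run the toric minimal model program along $\omega-s\rho$ on both sides of the mirror, and compute the thimbles by induction (§§2–4). We then compare integrals with flat sections by truncating the divergent series (§5). No Floer theory is used.

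Several ideas come from earlier work. The exceptional collections are mutations of those of Kawamata [Ka] and Ballard–Favero–Katzarkov [BFK]. The relation between the minimal model program and clusters of critical values appears in [GW, BDFKK, I4]. Our cycles are topological versions of Abouzaid's sections [Ab]. The inequality in Lemma 2.3 is the grade restriction rule of [HHP]. The equivariant computation in §5 follows [I1], and the growth estimates there are in the spirit of [I3].

## 2. Mirror cycles

In §§2–4 the presentation is arbitrary and $(\omega,\ell_0)$ is generic. We allow $X=X_\omega$ to be empty or zero-dimensional. If $r=0$, then $m=0$ and both $X$ and $Y_t$ are a point.

The letters $c,C$ denote positive constants independent of $t$. Put $\|w\|=\max|w_i|$ and $\mathbf 1=(1,\dots,1)$. Chains are identified with their subdivisions.

Let $\mathcal H$ be the group of families, defined for large $t$, of classes
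$$h_t\in H_n\big(Y_t\cap\{\|w\|\le C\},\ \{\operatorname{Re}W>c\}\big).$$
Two families are identified if they agree for large $t$ after increasing $C$ and decreasing $c$.

Let $g(\theta)=\cos\theta$ for $|\theta|\le\pi/2$, and $g(\theta)=\pi/2-|\theta|$ otherwise. This function is concave, 1-Lipschitz, and at most $\cos\theta$. For $x,\theta\in\mathbb R^m$ put
$$\Pi(x,\theta)=\sum e^{x_i}g(\theta_i),\qquad|\theta|_x=\Big(\sum e^{2x_i}\theta_i^2\Big)^{1/2}.$$
Then $\Pi$ is concave in $\theta$, and
$$\Pi(x,\theta)\le\operatorname{Re}W(e^{x+\mathbf i\theta}),\qquad|\Pi(x,\theta+\theta')-\Pi(x,\theta)|\le m|\theta'|_x.$$

For $y\in\mathbb L^\vee_{\mathbb R}$, let $M(x)y$ be the solution of $D\theta=y$ that minimizes $|\theta|_x$. It is linear in $y$, smooth in $x$, and unchanged when a multiple of $\mathbf 1$ is added to $x$. By minimality, $|M(x)y|_x\le C|y|e^{\max x}$.

**Lemma 2.1.** *Let $\mathcal K\subset\mathbb L^\vee_{\mathbb R}$ be compact. Let $V$ be a subspace contained in every subspace that is spanned by some of the $D_i$ and meets $\mathcal K$. There is $\delta>0$ such that*
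$$|M(x)y|_x\le C|y|e^{-\delta t}e^{\max x}\qquad(y\in V)$$
*whenever $D((\max x)\mathbf 1-x)/t$ is within distance $\delta$ of $\mathcal K$.*

*Proof.* Put $p=((\max x)\mathbf 1-x)/t$, so that $p_j\ge0$. The vector $Dp$ is within $C\delta$ of the span of $\{D_j:p_j\ge\delta\}$. There are finitely many such spans. So for small $\delta$ this span meets $\mathcal K$, and hence contains $V$. Therefore $D\theta=y$ has a solution of size $O(|y|)$ supported on $\{j:p_j\geq\delta\}$. Now use minimality. ∎

Consider the compact polytope
$$P=\{x\in\mathbb R^m:Dx=\operatorname{Re}\ell_t,\ \max x\le0\},$$
oriented so that $\Omega$ is positive. For $\xi\in\mathbb L^\vee$ put $y_\xi=\operatorname{Im}\ell_0-2\pi\xi$.

A *section for $\xi$* is a continuous map $\theta:P\to\mathbb R^m$ with $D\theta=y_\xi$ and $\Pi(x,\theta(x))\ge c$ on $\partial P$. By Lemma 2.1 with $\mathcal K=\{\omega\}$, the map $M(x)y_\xi$ is a section. We call it the *standard* section. The chain
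$$\operatorname{gr}\theta:\ x\mapsto\exp(x+\mathbf i\theta(x))$$
defines a class $\Gamma(\xi)\in\mathcal H$. Since $\Pi$ is concave, linear interpolation shows that the class does not depend on the section. Extend $\Gamma$ additively to the group ring $\mathbb Z[\mathbb L^\vee]$.

**Lemma 2.2.** *Let $I\subset\{1,\dots,m\}$, and let $\lambda_j=\lambda_j(t)\to-\infty$ for $j\in I$. Put $P_I=P\cap\{x_j\ge\lambda_j\ \forall j\in I\}$. For $A\subset I$ write $e_A=\sum_{j\in A}e_j$. Suppose that continuous maps $\theta_A:P_I\to\mathbb R^m$ satisfy*

- $D\theta_A=y_\xi$;
- $\theta_A=\theta_{A\cup\{j\}}$ *on* $\{x_j=\lambda_j\}$;
- $\Pi(x,\theta_A+2\pi e_A)\ge c$ *on* $P_I\cap\partial P$.

*Then $\sum_A(-1)^{|A|}\operatorname{gr}\theta_A$ represents $\sum_A(-1)^{|A|}\Gamma(\xi-De_A)$.*

*Proof.* The faces $x_j=\lambda_j$ cancel in pairs, so the chain is a relative cycle. The three conditions are convex. So the class is independent of the $\theta_A$, and it suffices to treat one choice.

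Let $\psi:\mathbb R\to[0,1]$ be continuous, zero on $(-\infty,0]$, and one on $[1,\infty)$. On all of $P$ define
$$\theta_A=M(x)y_\xi-2\pi\sum_{j\in A}\psi(x_j-\lambda_j)\big(e_j-M(x)D_j\big).$$
By Lemma 2.1, $|\theta_A+2\pi e_A|_x=o(1)$ on $\partial P$. Thus $\theta_A+2\pi e_A$ is a section for $\xi-De_A$, and it defines the same chain in $Y_t$ as $\theta_A$. Where $x_j\le\lambda_j$, the terms for $A$ and $A\cup\{j\}$ cancel. Only the part over $P_I$ remains. ∎

By the localization sequence in equivariant $G$-theory, $K(X)$ is the quotient of $\mathbb Z[\mathbb L^\vee]$ by the ideal generated by the elements
$$\prod_{j\in I}\big(1-\mathcal O(-D_j)\big),\qquad\omega\notin\operatorname{cone}(D_i:i\notin I).\tag{5}$$
For such $I$, take $\lambda_j=-\delta t$ with $\delta$ small. Then $P_I$ is empty for large $t$. Lemma 2.2 therefore shows that $\Gamma$ descends to a homomorphism
$$\Gamma:K(X)\to\mathcal H .$$

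If $\omega_-=\omega-s\rho$ with $s>0$, then the mirror for $(\omega_-,\ell_0)$ is $e^{ts}Y_t$. When this pair is generic, write $\Gamma_-$ for its cycle map.

Suppose the segment $[\omega,\omega_-]$ crosses a wall $a^\perp$, with $a\in\mathbb L$, at the point $\omega_0$. For $d\in\mathbb L\setminus\mathbb Qa$ we have
$$\langle\omega_0,d\rangle=\Big\langle\omega,\ d-\frac{\langle\rho,d\rangle}{\langle\rho,a\rangle}a\Big\rangle\ne0.\tag{6}$$
So $a^\perp$ is the only proper rational subspace containing $\omega_0$.

**Lemma 2.3.** *Suppose that $[\omega,\omega_-]$ meets no wall, or that it meets only $a^\perp$ and*
$$|\langle y_\xi,a\rangle|<\frac\pi2\sum|a_i| .$$
*Then $\Gamma(\xi)$ is represented by a representative of $\Gamma_-(\xi)$ rescaled by $e^{-ts}$, plus a chain on which $e^{-ts}\le\|w\|\le1$ and $\operatorname{Re}W\ge c\|w\|$.*

*Proof.* In the first case put $\theta^0=0$ and $V=\mathbb L^\vee_{\mathbb R}$. In the second, put $V=a^\perp$ and choose $\theta^0$ with all $|\theta^0_i|<\pi/2$ and $\sum a_i\theta_i^0=\langle y_\xi,a\rangle$. Set
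$$\theta=\theta^0+M(x)(y_\xi-D\theta^0).$$
Lemma 2.1, applied to the segment, gives $\Pi\ge ce^{\max x}$ wherever $-ts\le\max x\le0$. Cut $P$ along $\max x=-ts$. ∎

## 3. The mirror of a circuit

Let $(a_i)_{i\in S}$ be nonzero integers, and let $S_\pm=\{i:\pm a_i>0\}$. Put $\eta_\pm=\sum_{S_\pm}|a_i|$, and assume $\nu=\eta_+-\eta_->0$. For $\alpha\in(-\pi,\pi)$ define $p\in\mathbb C^S$ by
$$p_i=\log|a_i|+\mathbf i\alpha\quad(i\in S_+),\qquad p_j=\log|a_j|+\mathbf i(\alpha-\pi)\quad(j\in S_-).$$
Consider the function $f(\sigma)=\sum e^{\sigma_i}$ on the affine space
$$H_\alpha=\Big\{\sigma\in\mathbb C^S:\sum a_i(\sigma_i-p_i)=0\Big\}.$$
The point $p$ is critical, with $f(p)=\nu e^{\mathbf i\alpha}$. Write $x=\operatorname{Re}\sigma$ and $y_i=x_i-\log|a_i|$, and put
$$Q=\Big\{y:\sum a_iy_i=0,\ y_j\ge0\ \forall j\in S_-\Big\}.$$
On $Q$ we have $|y|\le C\max y$.

**Lemma 3.1.** *There are bounded continuous maps $\theta_A:Q\to\mathbb R^S$, for $A\subset S_-$, with the following properties.*

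1. *The graph $\{x+\mathbf i\theta_A\}$ lies in $H_\alpha$, and $\theta_A=\theta_{A\cup\{j\}}$ on $\{y_j=0\}$. Outside a compact set, $\Pi(x,\theta_A+2\pi e_A)\ge ce^{\max x}$.*
2. *Let $K_\alpha$ be the sum of these graphs with signs $(-1)^{|A|}$. Then $K_\alpha=T+T'+\partial B$, where $B$ is a compact chain, $T$ is an arbitrarily small smooth disc centred at $p$, and*
$$\operatorname{Re}(f-f(p))\ge c|\sigma-p|^2\ \text{ on }T,\qquad\operatorname{Re}(f-f(p))\ge c\|e^\sigma\|\ \text{ on }T'.$$

*Proof.* If $|S|=1$, then $H_\alpha$ is a point and the claim is trivial. Assume $|S|\ge2$.

*The case $\alpha=0$.* Choose a small $\epsilon>0$ with $\frac{\eta_-}{\eta_+}(\frac\pi2+\epsilon)\le\frac\pi2-\epsilon$. Choose $y_*$ with $e^{y_*/\eta_+}\sin\epsilon>1$. Choose a continuous function $h$ on $[0,\infty)$ with
$$\arccos e^{-y}\le h(y)\le\tfrac\pi2+\epsilon,$$
equal to the lower bound for $y\le y_*$ and to the upper bound for large $y$.

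For $j\in S_-$ put $h_j=-h(y_j)$ if $j\in A$, and $h_j=h(y_j)$ otherwise. Set
$$z_j=y_j+\mathbf ih_j,\qquad\hat z=\frac1{\eta_+}\sum_{j\in S_-}|a_j|z_j .$$
Define $(\theta_A)_j=h_j-\pi$ for $j\in S_-$, and $(\theta_A)_i=\operatorname{Im}\hat z$ for $i\in S_+$. Since $|\operatorname{Im}\hat z|\le\frac\pi2-\epsilon$, we have $\Pi(x,\theta_A+2\pi e_A)\ge e^{\max x}\sin\epsilon-C$. Property 1 follows.

Jensen's inequality in the variables of $S_+$, together with $\operatorname{Re}e^{z_j}\le1$, gives
$$\operatorname{Re}f\ge\eta_+\operatorname{Re}e^{\hat z}-\eta_-.$$
If some $y_j>y_*$ with $j\in S_-$, then $\operatorname{Re}e^{\hat z}>1$ by the choice of $y_*$. Otherwise $0$ and all the $z_j$ lie in the strictly convex set
$$\{\operatorname{Re}e^z\ge1,\ |\operatorname{Im}z|<\pi/2\},$$
and $\hat z$ is a convex combination of these points with positive weights. So $\operatorname{Re}f\ge\nu$ on $K_0$, with equality only at $p$.

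Near $p$ the graphs glue to a smooth oriented disc. Coordinates on it are the $h_j$, with $y_j=-\log\cos h_j$, and the differences $y_i-\operatorname{Re}\hat z$ for $i\in S_+$, which satisfy one linear relation. Twice the quadratic part of $\operatorname{Re}f$ is
$$\sum_{S_+}a_i(y_i-\operatorname{Re}\hat z)^2+\sum_{S_-}|a_j|h_j^2-\frac1{\eta_+}\Big(\sum_{S_-}|a_j|h_j\Big)^2.$$
This is positive definite because $\eta_-<\eta_+$. So property 2 holds for $\alpha=0$.

*Property 1 for general $\alpha$.* Add to each $\theta_A$ the bounded vector with components
$$\nu\alpha\,a_ie^{-2x_i}\Big/\sum_ja_j^2e^{-2x_j}.$$
Its $|\cdot|_x$-norm is $O(e^{\min x})$. Since $\nu\ne0$, the function $\max y-\min y$ is a norm on $\{\sum a_iy_i=0\}$. So property 1 holds uniformly in $\alpha$. After truncation, the $K_\alpha$ form a continuous family of cycles relative to $\{\operatorname{Re}f>\nu+1\}$.

*A gradient estimate.* For every $\epsilon>0$, uniformly in $\alpha$,
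$$\|df|_{H_\alpha}\|\ge c\|e^\sigma\|\quad\text{on }\{|f|\ge\nu+\epsilon\}.\tag{7}$$
Indeed, the left side is the distance from $e^\sigma$ to the line $\mathbb C(a_i)$. If (7) failed along a sequence, we would have $e^{\sigma_i}=\lambda(a_i+o(1))$ for some scalars $\lambda$. The equation of $H_\alpha$ would give $|\lambda|\to1$, and hence $|f|\to\nu$, a contradiction.

By (7), horizontal lifts of vector fields of linear growth on $\{|\lambda|\ge\nu+\epsilon\}\subset\mathbb C$ are bounded. This has three consequences.

- Parallel transport exists along paths in $\{|\lambda|>\nu\}$.
- The inclusion $\{\operatorname{Re}f>\nu+1\}\subset\{\operatorname{Re}f>\nu\}$ is a homology isomorphism.
- The pairs $(H_\alpha,\{\operatorname{Re}f>\nu+1\})$ form a trivial family. To see this, correct the constant vector field $\mathbf i\mathbf 1$ by a bounded vector field tangent to $H_\alpha$ so that it preserves $f$ on $\{|f|\ge\nu+\frac12\}$.

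*Property 2 for general $\alpha$.* Let $L_\alpha$ be the Lefschetz thimble of $p$ over the path
$$s\mapsto\nu e^{\mathbf i\alpha(1-s)+\epsilon s},\qquad0\le s\le1,$$
continued along the real axis to $\nu+2$. Here $\epsilon>0$ is small.

Both $K_0$ and $L_0$ generate the local Morse group of $p$ relative to $\{\operatorname{Re}f>\nu\}$. Hence $[K_0]=\pm[L_0]$ relative to $\{\operatorname{Re}f>\nu+1\}$. By continuity, $[K_\alpha]=\pm[L_\alpha]$ for all $\alpha$.

For a given $|\alpha|<\pi$ and small enough $\epsilon$, the real part of the path has positive derivative. So $\operatorname{Re}f$ has a unique, nondegenerate minimum on $L_\alpha$, at $p$. Take $T$ to be a small disc about $p$ in $\pm L_\alpha$. ∎

## 4. Thimbles and exceptional collections

The induction requires a class of potentials closed under elimination of variables. A *perturbation of $W$* is a family $G=G_t$ of holomorphic functions, on polydiscs exhausting $\mathbb C^m$, with $G_t(0)=0$ and $G_t\to W$ locally uniformly. By Cauchy's estimates, on bounded sets
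$$G(w)-G(\tilde w)=W(w-\tilde w)+o(1)\|w-\tilde w\|.\tag{8}$$
In particular $e^{ts}G(e^{-ts}w)$ is again a perturbation of $W$, for $s>0$.

Call $h\in\mathcal H$ a *thimble class with value $u=u_t$* if $u_t\to0$ and the following holds for some $C$ and all large $t$. There is a critical point of $G|_{Y_t}$ with value $u$, and the image of $h$ in
$$H_n\big(Y_t\cap\{\|w\|\le C\},\{\operatorname{Re}G>\operatorname{Re}u\}\big)$$
is the class of a small smooth disc centred at that point, on which $\operatorname{Re}G$ has a nondegenerate minimum. Such a critical point is nondegenerate, since the real part of its Hessian is positive definite on an $n$-dimensional real subspace.

**Proposition 4.1.** *Let $G$ be a perturbation of $W$. There are a full exceptional collection $(E_1,\dots,E_N)$ on $X_\omega$ and classes $\mathsf e_j\in[E_j]+\sum_{i<j}\mathbb Z[E_i]$ with the following properties.*

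(a) *Each $\Gamma(\mathsf e_j)$ is a thimble class, with value $u_j$.*

(b) *For large $t$, $\operatorname{Re}u_1>\dots>\operatorname{Re}u_N$.*

(c) *If $s>0$ and $\omega-s\rho$ lies on no wall, then exactly $\operatorname{rank}K(X_{\omega-s\rho})$ of the $u_j$ are $o(e^{-ts})$. The others satisfy $e^{ts}|\operatorname{Re}u_j|\to\infty$.*

*Proof.* We use induction on $r$, and then on the number of walls met by the ray $\{\omega-s\rho:s>0\}$. The case $r=0$ is trivial. If $r>0$, the ray eventually leaves $\operatorname{cone}(D_1,\dots,D_m)$. So if it meets no wall, $X$ is empty.

Let the first wall be $a^\perp$, met at $\omega_0=\omega-s_1\rho$. Take $a\in\mathbb L$ primitive with $\langle\omega,a\rangle>0$. Put $S=\{i:a_i\ne0\}$, and let $S'$ be its complement. Then $\nu=\sum a_i>0$, so §3 applies.

The $D_i$ with $i\in S'$ give a presentation with lattice $\mathbb L/\mathbb Za$. We mark its objects with a prime, and let $Z$ be its quotient at $\omega_0$. Let $X_-=X_{\omega-s_2\rho}$, with $s_2$ generic and slightly larger than $s_1$.

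By the first case of Lemma 2.3 and by (8), we may move $\omega$ along the ray towards $\omega_0$. So we may assume that $s_1$ is as small as we like, and that it avoids any given countable set.

**Step 1: the derived category.** Choose $\xi_1\in\mathbb L^\vee$ with $\langle\xi_1,a\rangle=1$. The substack $\{Z_j=0\ \forall j\in S_-\}$ of $X$ is a weighted projective bundle over $Z$. Let $\Phi_k:D^b(Z)\to D^b(X)$ be pull-back to this bundle, followed by push-forward to $X$ and tensoring with $\mathcal O(k\xi_1)$. For $\xi'\in a^\perp\cap\mathbb L^\vee$, the Koszul resolution gives
$$[\Phi_k\mathcal O(\xi')]=\mathcal O(\xi'+k\xi_1)\prod_{j\in S_-}\big(1-\mathcal O(-D_j)\big).\tag{9}$$

We use the wall-crossing theorem [BFK, Theorems 3.5.2 and 5.2.1]; see also [Ka, HL]. It states that the $\Phi_k$ are fully faithful. It also gives, for each $l\in\mathbb Z$, a fully faithful window functor $\Theta_l:D^b(X_-)\to D^b(X)$ with
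$$\Theta_l\mathcal O(\xi)=\mathcal O(\xi)\quad\text{if }\ l\le\langle\xi,a\rangle<l+\eta_-.\tag{10}$$
For $k_0\le l\le k_0+\nu$, the images of these functors form a semiorthogonal decomposition
$$D^b(X)=\langle\Phi_{k_0},\dots,\Phi_{l-1},\Theta_l,\Phi_l,\dots,\Phi_{k_0+\nu-1}\rangle.\tag{11}$$
The cited statement is the case $l=k_0+\nu$. The other cases follow by Serre duality, because tensoring with $K_X^{-1}=\mathcal O(\rho)$ carries the image of $\Phi_k$ to that of $\Phi_{k+\nu}$. If $Z$ or $X_-$ is empty, the corresponding blocks are zero.

Define
$$\alpha_k=\big(\langle\operatorname{Im}\ell_0,a\rangle-2\pi k-\pi\eta_-\big)/\nu.$$
Let $k_0,\dots,k_0+\nu-1$ be the integers with $|\alpha_k|<\pi$. By genericity, the corresponding numbers $\cos\alpha_k$ are distinct and nonzero. Let $l$ be the least integer with $\alpha_l<\pi/2$.

Give the block $\Phi_k$ the angle $\alpha_k$, and give $\Theta_l$ the angle $\pi/2$. These angles decrease along (11). Now list the blocks by decreasing cosine of the angle. Every initial segment of the list consists of consecutive blocks of (11). Whenever the next block lies to the left of the segment, mutate it to the right through the segment. This does not change its classes modulo the $K$-group of the segment.

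By induction, each block has an exceptional collection and associated classes. We obtain a full exceptional collection on $X$. We take the $\mathsf e_j$ to be the images of the associated classes under $\Theta_l$ and the $\Phi_k$. It suffices to prove two claims.

- **Claim 1.** $\Theta_l$ carries a class that gives a thimble with value $u_-$ for the perturbation $e^{ts_2}G(e^{-ts_2}w)$ to one that gives a thimble with value $e^{-ts_2}u_-$.
- **Claim 2.** Let $R$ be defined by $\nu\log R=\langle\operatorname{Re}\ell_t,a\rangle-\sum_S a_i\log|a_i|$, and let $R'=e^{-2ts_1}$. For each $k$ there are a generic pair and a perturbation for $Z$, and a number $u^*=R(\nu e^{\mathbf i\alpha_k}+o(1))$, such that $\Phi_k$ carries a class that gives a thimble with value $u'$ to one that gives a thimble with value $u^*+R'u'$.

Indeed, $R$ is a constant multiple of $e^{-ts_1}$. So the claims give (a). The real parts of values from different blocks are ordered as the cosines of their angles, which gives (b). Property (c) follows from these sizes and from (c) for $X_-$.

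**Step 2: proof of Claim 1.** On $X_-$, relation (5) holds with $I=S_-$. It has unique terms of the extreme weights $0$ and $\eta_-$ with respect to $a$. Hence $K(X_-)$ is generated by the line bundles in (10).

Put $\eta=\eta_++\eta_-$. If $\langle\xi,a\rangle=k$, then $\langle y_\xi,a\rangle=\nu\alpha_k+\pi\eta_-$. By the choice of $l$, each $\xi$ in (10) therefore satisfies
$$-\frac\pi2\eta<\frac\pi2\eta-2\pi\eta_-<\langle y_\xi,a\rangle<\frac\pi2\eta .$$
So Lemma 2.3 applies. By (8), the additional chains lie in $\{\operatorname{Re}G\ge ce^{-ts_2}\}$. Since $u_-\to0$, Claim 1 follows.

**Step 3: eliminating the circuit variables.** Assume $Z\neq\emptyset$, fix $k$, and use §3 with $\alpha=\alpha_k$. For $\sigma\in H_\alpha$ put
$$\ell'(\sigma)=\ell_t-2\pi\mathbf ik\xi_1-\sum_{i\in S}(\log R+\sigma_i)D_i.$$
By the definitions of $R$ and $\alpha_k$, this lies in $a^\perp\otimes\mathbb C$.

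Let $Y'$ be the mirror of $Z$ with parameter $\ell'(p)$. Then $Y'/R'$ is the mirror family of a pair $(\omega',\ell_0')$, where
$$\omega'=\omega_0-s_1\rho',\qquad\operatorname{Im}\ell_0'\equiv\operatorname{Im}\ell_0-\frac{\langle\operatorname{Im}\ell_0,a\rangle}\nu\sum_{i\in S}D_i\pmod{\pi\mathbb L^\vee_{\mathbb Q}}.$$
By (6), and the same computation for $\operatorname{Im}\ell_0'$, this pair is generic for all but countably many $s_1$. For small $s_1$ its quotient is $Z$.

Choose a linear function $\mathsf n(\sigma)\in\mathbb C^{S'}$ of $\sigma-p$ with $D'\mathsf n(\sigma)=\ell'(p)-\ell'(\sigma)$. Define
$$F(\sigma,w')=(Re^\sigma,\ w'e^{-\mathsf n(\sigma)}).$$
It maps $H_\alpha\times Y'$ locally biholomorphically to $Y_t$.

Let $w'\in\mathbb C^{S'}$ with $\|w'\|\le CR'$. The function $\sigma\mapsto R^{-1}G(F(\sigma,w'))$ tends locally uniformly to $f$. It differs from its value for $w'=0$ by $O(R'/R)$. So it has a unique critical point $p+\delta(w')$ near $p$. This point is holomorphic in $w'$, and
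$$\delta_0:=\delta(0)=o(1),\qquad\delta(w')-\delta_0=O(R'/R).$$
Write the corresponding critical value of $G$ as $u^*+G'(w')$, with $G'(0)=0$. By (8),
$$u^*=R(\nu e^{\mathbf i\alpha}+o(1)),\qquad G'(w')=W'(w')+o(R').$$
Thus $G'(R'w')/R'$ is a perturbation of $W'$. This is the perturbation in Claim 2.

The function
$$R^{-1}\big(G(F(\sigma+\delta(w'),w'))-u^*-G'(w')\big)-\big(f(\sigma)-f(p)\big)$$
vanishes to second order at $p$ and tends to zero locally uniformly. It is therefore $o(1)|\sigma-p|^2$. By Lemma 3.1, for $\sigma\in T$,
$$\operatorname{Re}G\big(F(\sigma+\delta(w'),w')\big)\ge\operatorname{Re}\big(u^*+G'(w')\big)+cR|\sigma-p|^2.\tag{12}$$
Changing the shift $\delta(w')$ by $O(R'/R)$ changes $G$ by $O(R'|\sigma-p|+R'^2/R)$. So (12) remains true for such shifts, with a smaller $c$ and an error $O(R'^2/R)=o(R')$.

**Step 4: product chains.** Fix $\xi'\in a^\perp\cap\mathbb L^\vee$. Over $\sigma\in H_\alpha$ consider the chain
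$$x'\mapsto\Big(Re^\sigma,\ \exp\big(x'+\mathbf iM'(x')(\operatorname{Im}\ell'(\sigma)-2\pi\xi')\big)\Big),\tag{13}$$
defined on the polytope $\{D'x'=\operatorname{Re}\ell'(\sigma),\ \max x'\le0\}$.

We only use $\sigma$ with $\operatorname{Im}\sigma$ bounded and $|\operatorname{Re}\sigma|\le C_0ts_1$, where $C_0$ depends only on $a$. For these,
$$-\operatorname{Re}\ell'(\sigma)/t=\omega_0+O(s_1)+o(1).$$
For small $s_1$ the polytopes thus have constant combinatorial type and form a trivial bundle. For a chain $\Delta$ in this region of $H_\alpha$, let $\Delta\boxtimes\xi'$ be the chain swept out by (13).

Apply Lemma 2.1 to the primed presentation with $\mathcal K=\{\omega_0\}$. For small $s_1$ it gives:

> (∗) Wherever $\max x'\ge\log R'-O(1)$, the $S'$-arguments in (13) have $|\cdot|_{x'}$-norm $o(e^{\max x'})$. In particular, the $S'$-coordinates are within $o(e^{\max x'})$ of positive real numbers.

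Elsewhere, the $S'$-coordinates contribute $O(R')$ to both $W$ and $\Pi$.

Truncate $K_\alpha$ and $T'$ at $\|Re^\sigma\|=1$. The chain $K_\alpha\boxtimes\xi'$ has the form required in Lemma 2.2, with $I=S_-$, $\xi=\xi'+k\xi_1$ and $\lambda_j=\log(R|a_j|)$. To check positivity on $\partial P$, note that the $S$-part and the $S'$-part of $\Pi$ are both at least $-o(1)$. The part containing a coordinate of modulus one is at least $c$, by Lemma 3.1(1) or by (∗).

By (9), this chain represents $\Gamma(\Phi_k\mathcal O(\xi'))$. The homology $B\boxtimes\xi'$, followed by translation by $\delta_0$, shows that the same class is represented by
$$(T+\delta_0)\boxtimes\xi'+(T'+\delta_0)\boxtimes\xi'.\tag{14}$$
The side boundaries of both homologies lie in $\{\operatorname{Re}W>c\}$, by the same estimates.

**Step 5: proof of Claim 2.** Let $\mathsf e'\in K(Z)$ give a thimble with value $u'$. Put $u=u^*+R'u'$ and $\mathcal U=\{\operatorname{Re}G>\operatorname{Re}u\}$. Note that $u-u^*=o(R')$. We reduce (14) modulo $\mathcal U$.

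By (8), Lemma 3.1(2) and (∗), we have $\operatorname{Re}G\ge\operatorname{Re}u^*+cR$ on the second chain of (14). So that chain lies in $\mathcal U$.

Write the first chain as
$$(\sigma,x')\mapsto F(\sigma,w'(\sigma,x')),\qquad\sigma\in T+\delta_0,$$
where now $x'=\log|w'(\sigma,x')|$ and $D'x'=\operatorname{Re}\ell'(p)$. On the part where $\max x'\ge\log R'$, we have $\operatorname{Re}G\ge\operatorname{Re}u^*+cR'$. This follows from (12) at $w'=0$, together with (8) and (∗). So this part also lies in $\mathcal U$.

What remains is parametrized by $(T+\delta_0)\times P'$, where $P'=\{\max x'\le\log R'\}$. The chain $\Delta_{\xi'}:x'\mapsto w'(p,x')$ on $P'$ is the standard cycle for $\xi'$, rescaled by $R'$.

Take $T$ so small that $|\operatorname{Im}\mathsf n_i|\le1$ on a ball about $p$ containing $T+\delta_0$. By (∗), $\operatorname{Re}W'(w'(\sigma,x'))\ge R'/3$ for $\sigma$ in this ball and $x'\in\partial P'$. We now make two homotopies.

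- Deform $w'(\sigma,x')$ to $w'(p,x')$ by moving its first argument along a segment.
- Deform the shift $\delta_0$ linearly to $\delta(w')$.

By (12) and the remark after it, the boundary stays in $\mathcal U$ throughout. Hence $\Gamma(\Phi_k\mathcal O(\xi'))$ equals, modulo $\mathcal U$, the image of $T\times\Delta_{\xi'}$ under
$$\widetilde F(\sigma,w')=F(\sigma+\delta(w'),w').$$

By (12), $\widetilde F$ is a map of pairs
$$(T,\partial T)\times\big(Y'\cap\{\|w'\|\le CR'\},\{\operatorname{Re}G'>R'\operatorname{Re}u'\}\big)\longrightarrow(Y_t\cap\{\|w\|\le1\},\mathcal U).$$
Write $\mathsf e'$ as a combination of line bundles. We find that $\Gamma(\Phi_k\mathsf e')$ is, modulo $\mathcal U$, the image of the product of $T$ with the thimble disc of $\mathsf e'$. The centre of this product is a critical point of $G|_{Y_t}$ with value $u$. By (12), it is the unique minimum of $\operatorname{Re}G$ on the product, and it is nondegenerate. This proves Claim 2 and the proposition. ∎

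**Corollary 4.2.** *Let $X_\omega\ne\emptyset$ and $n\ge1$. For large $t$, the critical points with $|\operatorname{Re}W|\le1$ are exactly the $N$ points given by Proposition 4.1 for $G=W$. The map $\Gamma$ induces an isomorphism $K(X)\to\Lambda_t$.*

*Proof.* Choose $s\gg0$ so that $\omega_+=\omega+s\rho$ is generic and $\rho$ lies in the closure of its extended Kähler cone. By [I1, §§4.2–4.3], two facts hold for $q$ in a dense Zariski open set:

- $\operatorname{Re}W$ satisfies the Palais–Smale condition;
- $W$ has exactly $\operatorname{rank}K(X_{\omega_+})$ critical points, counted with multiplicity (Kouchnirenko's theorem).

The point $q_t$ lies in this set for large $t$. Indeed, by genericity of $\omega$, one monomial dominates in any given nonzero Laurent polynomial.

Proposition 4.1 for $\omega_+$ therefore accounts for all critical points of $W$. By (c), exactly $N$ of the critical values on $Y_t$ tend to zero, and the others have $|\operatorname{Re}u|\to\infty$. This proves the first assertion.

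By Morse theory, for any fixed $C,c>0$ and large $t$,
$$\Lambda_t\cong H_n(\{\operatorname{Re}W>-C\},\{\operatorname{Re}W>c\}).$$
This group is free on the $N$ thimbles. By (a) and (b), the classes $\Gamma(\mathsf e_j)$ are triangular in this basis, with diagonal entries $\pm1$. ∎

If $\rho\in\overline{\mathcal C}$, there are no other critical points, and $\Lambda_t$ is the whole thimble lattice considered in [I1].

## 5. Oscillatory integrals and flat sections

We return to the full presentation. On $\mathcal C^\vee$ we have $|d_i|\le C|d|$, and $|q_t^d|\le e^{-t|d|/2}$ for large $t$. Fix $0<\kappa\le\frac12$ such that $\kappa|d_i|\le|d|/4$ on $\mathcal C^\vee$.

From now on, $O(\cdot)$ refers to $z\to+0$ with $t$ fixed and large. Implied constants may depend on $t$. We will repeatedly use the following estimate: for any fixed $C$ and all sufficiently large $t$,
$$\sum_{|d|>\kappa/z}C^{|d|}|q_t^d|\le e^{-\kappa/z}\sum_d(eC)^{|d|}|q_t^d|=O(e^{-\kappa/z}).\tag{15}$$

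**Lemma 5.1.** *Fix $b$ and $\xi$. For large $t$ and a suitable section $\theta$ for $\xi$,*
$$\int_{\operatorname{gr}\theta}w^be^{-W/z}\Omega=(2\pi z)^{n/2}\big([\Box_bI](\ell_t,-z),\,z^{-\mu}z^{c_1}\Psi(\mathcal O(\xi))\big)+O(e^{-\kappa/(2z)}).$$

*Proof.* Put $\ell=\ell_t-2\pi\mathbf i\xi$.

*An exact expansion.* For small $\delta$, the sets $\{x_j<-\delta t\ \forall j\in J\}$, indexed by the vertex sets $J$, cover $P$. On each of them take the solution of $D\theta=y_\xi$ supported on $J$. Glue these solutions by a smooth partition of unity. The result $\theta$ is bounded, and $\theta_i=0$ wherever $x_i\ge-\delta t$. So it is a section.

For generic $\beta\in\mathbb C^m$ we claim that
$$\int_{\operatorname{gr}\theta}e^{\beta\cdot\zeta}\,\Omega=\sum_J\frac{e^{\langle\ell,\tilde d\rangle}}{|\det D_J|}\prod_{i\notin J}\frac1{\beta_i-\tilde d_i},\tag{16}$$
where $\zeta=x+\mathbf i\theta(x)$, and $\tilde d\in\mathbb L_{\mathbb C}$ is determined by $\tilde d_j=\beta_j$ for $j\in J$.

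To see this, consider the integral over $x\mapsto x+s\theta(x)$. It is an entire function of $s$. For small real $s$, this map is a diffeomorphism from $P$ onto the polytope with parameter $\operatorname{Re}\ell+sy_\xi$. Brion's formula [Br] expresses the integral of an exponential over a polytope as the sum of the meromorphically continued integrals over its vertex cones. This gives (16) with that parameter in place of $\ell$. Now put $s=\mathbf i$.

Expand $e^{-W/z}$ in its Taylor series and apply (16) to each term:
$$\int_{\operatorname{gr}\theta}e^{\beta\cdot\zeta-W/z}\,\Omega=\sum_J\sum_{k\in\mathbb Z_{\ge0}^J}\frac{e^{\langle\ell,\tilde d\rangle}}{|\det D_J|}\prod_{j\in J}\frac{(-1/z)^{k_j}}{k_j!}\prod_{i\notin J}\gamma(\beta_i-\tilde d_i).\tag{17}$$
Here $\tilde d_j=k_j+\beta_j$ for $j\in J$, and
$$\gamma(s)=\sum_{k\ge0}\frac{(-1/z)^k}{k!\,(k+s)}=z^s\Gamma(s)-\int_1^\infty e^{-y/z}y^{s-1}dy.$$

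Take $\beta=b+\epsilon\beta^*$, with $\beta^*$ generic and $\epsilon$ on a small fixed circle about $0$. All arguments of $\gamma$ then stay a fixed distance away from $\mathbb Z$. So the multiple series converges absolutely, which justifies (17). Assign to each term the index $d=\tilde d|_{\epsilon=0}\in\mathbb K$.

*Truncation.* For $0<\delta<1$ we have
$$\gamma(s)=\int_\delta^1e^{-y/z}y^{s-1}dy+\delta^s\sum_{k\ge0}\frac{(-\delta/z)^k}{k!\,(k+s)}.$$
Hence $|\gamma(s)|\le C\delta^{-|s|-1}e^{\delta/z}$. Also $z^{-k}/k!\le\delta^{-k}e^{\delta/z}$. A term of index $d$ is therefore
$$O\big(C_\delta^{|d|}\,|q_t^d|\,e^{m\delta/z}\big),$$
with $C_\delta$ independent of $t$.

Take $\delta=\kappa/(2m)$. By (15), the terms with $|d|>\kappa/z$ sum to $O(e^{-\kappa/(2z)})$. In the other terms, $|s|\le1/(2z)$ for small $z$, so
$$|\gamma(s)-z^s\Gamma(s)|\le2ze^{-1/z}.$$
It follows that (17) equals $\sum_{|d|\le\kappa/z}T_d^\beta+O(e^{-\kappa/(2z)})$, uniformly on the circle. Here $T_d^\beta$ is the following sum over the pairs $(J,k)$ of index $d$:
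$$T^\beta_d=\sum\frac{e^{\langle\ell,\tilde d\rangle}z^{\sum_i(\beta_i-\tilde d_i)}}{|\det D_J|}\prod_{j\in J}\frac{(-1)^{k_j}}{k_j!}\prod_{i\notin J}\Gamma(\beta_i-\tilde d_i).$$

*The limit $\epsilon\to0$.* First let $b=0$. The fixed point of $X$ labelled by $J$ has a stabilizer of order $|\det D_J|$. With $\beta$ as equivariant parameters, the $i$-th equivariant divisor class restricts there to $\beta_i-\tilde d_i+d_i$.

At $x=0$, the function $x\Gamma(x-k)$ equals $(-1)^k/k!$ for integers $k\ge0$, and vanishes for integers $k<0$. Hence $T_d^\beta$ is the Atiyah–Bott localization sum for an equivariant integral over the compact stack $X_d$. It is therefore holomorphic in $\epsilon$ inside the circle, and at $\epsilon=0$ it equals
$$T_d^0=q^d\int_{X_d}e^{-\bar\ell}\,z^{c_1-\langle\rho,d\rangle}\prod_{d_i\in\mathbb Z}\bar D_i\Gamma(\bar D_i-d_i)\prod_{d_i\notin\mathbb Z}\Gamma(\bar D_i-d_i).$$

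On the inertia component inverse to that of $\mathbf 1_d$, the Gamma class is $\prod_i\Gamma(1-\{d_i\}+\bar D_i)$. The functional equation of the Gamma function gives
$$\Gamma(1-\{d_i\}+x)\frac{\prod_{c\le0}(x-c)}{\prod_{c\le d_i}(x-c)}=\begin{cases}x\Gamma(x-d_i),&d_i\in\mathbb Z,\\ \Gamma(x-d_i),&d_i\notin\mathbb Z.\end{cases}$$
By homogeneity, $z^{n/2+\mu}I_d(\ell,-z)=z^{-\langle\rho,d\rangle}I_d(\ell,-1)$. Replacing $\ell_t$ by $\ell_t-2\pi\mathbf i\xi$ multiplies $q^de^{-\bar\ell}$ by $e^{-2\pi\mathbf i\langle\xi,d\rangle}e^{2\pi\mathbf i\bar\xi}$. This is the Chern character factor of $\Psi(\mathcal O(\xi))$ on the inverse component. Altogether,
$$T_d^0=(2\pi z)^{n/2}\big(I_d(\ell_t,-z),\,z^{-\mu}z^{c_1}\Psi(\mathcal O(\xi))\big).$$

For general $b$, the formula for $T_d^\beta$ gives
$$T_d^{\beta+e_i}=-z(\partial_i-\beta_i)T_d^\beta.$$
So $T_d^\beta$ is again holomorphic in $\epsilon$, and its value at $\epsilon=0$ is obtained by replacing $I_d$ with $\Box_bI_d$. The left side of (17) is entire in $\epsilon$. Averaging over the circle proves the lemma. ∎

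Call a series $\sum a_d(z)q^d$ *tame* if for every $\delta>0$ there is $C$ with
$$\|a_d(z)\|\le C^{1+|d|}e^{\delta/|z|}\qquad\text{for }\ 0<|z|\le\frac1{1+|d|}.$$
Products of tame series are tame, since the number of decompositions $d=d'+d''$ grows polynomially in $|d|$. Put $\mathsf S=L(\tau,z)e^{\bar\ell/z}$, which is a power series in $q$.

**Lemma 5.2.**

1. *For each $\delta>0$ there is $C$ such that the $q^d$-coefficients of $\mathsf S^{\pm1}$ are bounded by $C^{1+|d|}e^{\delta/|z|}$ for all $0<|z|\le1$.*
2. *For each $b$ there is $C$ such that $\|v^b_d(z)\|\le C^{1+|d|}$ for $|z|\le1/(1+|d|)$.*

*Proof.* 1. Since the quantum product converges, the differential equations for $L$ show that $\mathsf S$ is holomorphic for small $q$ and all $z\ne0$ [I1, §3.3]. The matrix $\mathsf Sz^{-\mu}z^{c_1}$ solves (1).

At $q=0$ the operator $\mathcal E\star$ is $c_1\cup$, which is nilpotent. So in a suitable norm, $\|\mathcal E\star\|<\delta/2$ for small $q$. Gronwall's inequality along rays from $|z|=1$ gives $\|\mathsf S\|\le Ce^{\delta/|z|}$ there. Now apply Cauchy's inequalities on a torus $\operatorname{Re}\ell=-t_0\omega$. The bound for $\mathsf S^{-1}$ follows, as it is the adjoint of $\mathsf S(-z)$.

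2. We first check that $e^{-\bar\ell/z}\Box_bI$ is tame. For $|z|\le1/(1+|d|)$, each of the at most $C(1+|d|)$ linear factors in a numerator is bounded. The inverse of a denominator with $k\ge1$ factors is bounded by $|z|^{-k}/(k-1)!$ times a fixed polynomial in $k$ and $1/|z|$. Since $|z|^{-k}/k!\le\delta^{-k}e^{\delta/|z|}$, tameness follows.

Thus $v^b=\mathsf S\,e^{-\bar\ell/z}\Box_bI$ is tame. Taking $\delta=1$ gives the required bound on the circle $|z|=1/(1+|d|)$. As $v_d^b$ is a polynomial in $z$, the maximum principle extends the bound to the disc. ∎

**Proof of Theorem A(3).** We have $\Box_bI=e^{\bar\ell/z}\mathsf S^{-1}v^b$. The difference $\mathsf S^{-1}[v^b]-[\mathsf S^{-1}v^b]$ is the sum of the terms
$$(\mathsf S^{-1})_{d'}\,v^b_{d''}\,q^{d'+d''},\qquad|d''|\le\kappa/|z|<|d'+d''|.$$
By Lemma 5.2 with $\delta=\kappa/2$, and by (15), it is $O(e^{-\kappa/(2|z|)})$.

Insert this in Lemma 5.1, and use that the adjoint of $L(-z)^{-1}$ is $L(z)$. The remaining factors grow at most polynomially in $1/z$. This gives (4) for $E=\mathcal O(\xi)$. Changing the representative of a class in $\mathcal H$ changes the integral by $O(e^{-c/z})$, with $c$ independent of $t$. Finitely many line bundles generate $K(X)$, so (4) holds for all $E$.

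By Lemma 5.2(2) and dominated convergence, $[v^b](q_t,z)\to v^b(q_t,0)$ as $z\to0$. It remains to find a basis among these limits. Below, $O(q)$ denotes a series without constant term.

Let $j$ be an index corresponding to a Box element, with twisted unit $\mathbf 1_j$. Expressing that element through the rays of its cone gives a relation $d^{(j)}\in\mathbb K$. Its $j$-th coordinate is $1$, and its other coordinates lie in $(-1,0]$. By the splitting of the extended Kähler cone [I1, §4.1.2], every $d\in\mathbb K$ with $d_j\neq0$ lies in $d^{(j)}+\mathcal C^\vee$. The formula for $I$ then gives
$$v^{e_j}=q^{d^{(j)}}(\mathbf 1_j+O(q)).$$
Also $v^0=1+O(q)$. If $i$ is a ray index, (3) gives
$$v^{b+e_i}|_{z=0}=(\bar D_i\cup{}+O(q))\,v^b|_{z=0}.$$
The cohomology of each inertia component is generated from its unit by the $\bar D_i$. So for a suitable finite set of $b$, the vectors $v^b(q_t,0)$, after rescaling, converge to a basis of $H$ as $t\to\infty$. ∎

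## 6. Proofs of Theorem A(1), (2) and Theorem B

Take $E_j$, $\mathsf e_j$ and $u_j$ from Proposition 4.1 with $G=W$. Let $p_j\in Y_t$ be the corresponding critical points. Fix $t$ so large that all $|u_j|$ are smaller than the constant $c$ in (4).

Since $\Gamma(\mathsf e_j)$ is a thimble class, Laplace's method gives
$$\int_{\Gamma(\mathsf e_j)}w^be^{-W/z}\Omega=(2\pi z)^{n/2}e^{-u_j/z}\big(c_j\,p_j^{\,b}+O(z)\big),\qquad c_j\ne0 .$$
By Theorem A(3), the vector $\varphi_j=e^{u_j/z}s_{\mathsf e_j}(\tau_t,z)$ has a nonzero limit as $z\to+0$.

By (1),
$$\frac{d\varphi_j}{d(1/z)}=-(\mathcal E\star-u_j-z\mu)\varphi_j.$$
Both $\varphi_j$ and this derivative converge as $1/z\to\infty$, so the derivative tends to zero. Hence $u_j$ is an eigenvalue of $\mathcal E\star_{\tau_t}$. The $N$ numbers $u_j$ are distinct, so they are all the eigenvalues, and $\star_{\tau_t}$ is semisimple. Together with Corollary 4.2, this completes the proof of Theorem A.

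The $u_j$ have distinct real parts, so the phase $\phi=-\pi/2$ is admissible. Its sector contains both rays $\arg z=0$ and $\arg z=-\pi$. Let $F_j$ be the space of flat sections that are $O(e^{-\operatorname{Re}u_j/z})$ as $z\to+0$. Then
$$F_j=\operatorname{span}(s_1^\phi,\dots,s_j^\phi)=\operatorname{span}(s_{\mathsf e_1},\dots,s_{\mathsf e_j})=\operatorname{span}(s_{E_1},\dots,s_{E_j}).$$

The pairing $[s_i^\phi,s_j^\phi)$ is independent of $z$. As $z\to+0$ it equals
$$e^{(u_i-u_j)/z}\big((\psi_i,\psi_j)+o(1)\big).$$
So it is $0$ for $i>j$ and $1$ for $i=j$. By (2), the same holds for $[s_{E_i},s_{E_j})$.

In particular the pairing is nondegenerate on $F_{j-1}$. Thus $\{s\in F_j:[s,F_{j-1})=0\}$ is a line. It contains both $s_j^\phi$ and $s_{E_j}$, and both have self-pairing $1$. Therefore
$$s_j^\phi=\pm s_{E_j}.$$
Replacing $E_j$ by $E_j[1]$ where necessary proves Theorem B at $(\tau_t,-\pi/2)$.

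Finally, the semisimple locus is the complement of a proper analytic subset, so it is connected. When the point and the phase vary, the asymptotic basis changes by mutations with respect to $[\cdot,\cdot)$ and by signs [GGI, §§2.6 and 4]. By (2), these changes are realized by mutations and shifts of the exceptional collection. This proves Theorem B in general. ∎
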